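\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}

\numberwithin{table}{section}
\numberwithin{equation}{section}

\begin{document}

\title[Gonality in Shimura families]{The gonality of curves in Shimura families of abelian varieties}
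\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a Shimura family of simple abelian varieties whose members contain curves of gonality $d$ has dimension at most $4d-2$. The bound does not depend on the genus of the curves, the dimension of the abelian varieties, or the type of the Shimura variety. We deduce it from a bound for Shimura families that occur as isogeny factors in the Jacobians of Galois covers of the line, which is linear in the degree of the relevant representation. We finish with applications to CM points, real multiplication, abelian varieties of Weil type and Kuga-Satake varieties.
\end{abstract}

\maketitle

\section{Introduction}

Pirola \cite{Pir} proved that a very general complex abelian variety of dimension $g\geq 3$ contains no hyperelliptic curve, and Alzati and Pirola \cite{AP} excluded trigonal curves for $g \geq 4$. Voisin \cite{Voi} then showed that the least gonality of a curve in such a variety tends to infinity with $g$, and Martin \cite{Mar} obtained the lower bound $\lceil 2g/3+1\rceil$. All of these results concern the full Siegel moduli space.

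Much less is known about smaller families. Naranjo and Pirola \cite{NP} showed that a family of abelian $g$-folds dominated by hyperelliptic Jacobians has at most $2g-1$ moduli, and asked how large a family dominated by $d$-gonal Jacobians can be. The hyperelliptic locus shows that, for arbitrary families, any answer must grow with $g$.

For Shimura varieties, the Coleman-Oort conjecture leads one to expect stronger restrictions. Moonen \cite{Moo} determined which full families of cyclic covers of the line give Shimura varieties, Mohajer and Zuo \cite{MZ} studied the same question for abelian covers, and Chen, Lu and Zuo \cite{CLZ} proved the conjecture for superelliptic curves of genus at least $8$. Their results concern the whole Jacobian. An isogeny factor is more flexible, as its complement is unconstrained: every Shimura family occurs as a factor in some family of Jacobians.

In this paper we address the question of Naranjo and Pirola for Shimura varieties, and show that here the dependence on $g$ disappears. We call a Shimura family \emph{simple} if its very general member is a simple abelian variety.

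\begin{theorem}\label{gonthm}
Let $\calA\to Z$ be a simple Shimura family and let $A$ be a very general member. If a smooth projective curve of gonality $d$ has a non-constant map to $A$, then
\[\dim Z\leq 4d-2.\]
\end{theorem}

What actually controls $\dim Z$ is the degree of a representation of the monodromy group. Let $C\to\Proj^1$ be a Galois cover with group $H$, and let $V$ be an irreducible complex representation of $H$. Denote by $J_V\subset J(C)$ the isotypic abelian subvariety attached to $V$ and its Galois conjugates. We say that $A$ \emph{occurs in} $(C,V)$ if $\Hom(J_V,A)\neq0$.

\begin{theorem}\label{repthm}
Let $\calA\to Z=\Gamma\backslash D$ be a simple Shimura family. Suppose that a very general member occurs in some pair $(C,V)$ with $\dim V=\rho$. Then either $\dim Z\leq 4\rho$, or $D$ is a complex ball, $V$ is not self-dual and
\[\dim Z\leq\max(6\rho+4,\,8\rho-2).\]
\end{theorem}

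No bound is placed on the order of $H$ or on the number of branch points. Sharper inequalities for the domains other than balls are given in Proposition \ref{higherrank}. We do not claim that the constants are optimal in general. For $\rho=1$ the bound is $10$, while a family of Deligne and Mostow has dimension $9$, and we do not decide whether $10$ occurs.

The proof restricts the family of curves to a small subvariety of $D$, usually transcendental in $Z$, along which some of the $1$-forms have constant periods. We wedge these forms together on the total space, as in the adjoint construction of Collino and Pirola \cite{CP}, which is also the tool used in \cite{NP}. Gao's Ax-Schanuel theorem \cite{Gao1} shows that the wedge is nonzero; this use of functional transcendence follows work on the rank of the Betti map \cite{ACZ}\cite{Gao1}\cite{Gao2}. Counting the zeros of the wedge then gives an inequality of Reid-Tai type \cite{Rei}\cite{Tai}. For balls we average this inequality over Galois conjugates, in the manner of Koll\'ar and Larsen \cite{KL}.
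\medskip

The paper is organized as follows. Section \ref{background} collects the facts we need about Shimura families, the Ax-Schanuel theorem and ages. In Section \ref{covers} we study families of Galois covers and prove the basic inequality. In Section \ref{bounds} we apply it to each type of domain, prove the two theorems and give examples. We work over $\C$ throughout.

\section{Background material}\label{background}

\subsection{Shimura families}\label{shimura}

By a \emph{Shimura family} we mean the polarized abelian scheme $\calA\to Z=\Gamma\backslash D$ over a positive-dimensional connected Shimura variety of Hodge type, with $\Gamma$ neat. Let $G$ be its generic Mumford-Tate group. The domain is a product $D=D_1\times\cdots\times D_r$, with one irreducible factor for each non-compact simple factor $\mathfrak g_i$ of the real Lie algebra of $G^{\mathrm{der}}$.

Let $w\in D$ be Hodge generic, with fibre $A$. The rational sub-Hodge structures of sums of copies of $H^1(A,\Q)$ are exactly the $G$-submodules. If the family is simple, then $H^1(A,\Q)$ is an irreducible $G$-module. The irreducible constituents of $H^1(A,\C)$ are then Galois conjugate, so they all have the same dimension.

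The tangent space $\pp=T_wD$ is an abelian subalgebra of $\mathrm{Lie}(G_\C)$, which maps $H^{1,0}(A)$ to $H^{0,1}(A)$ and kills $H^{0,1}(A)$. The map $\xi\mapsto\exp(\xi)w$ is an algebraic chart on the compact dual of $D$, and the space of holomorphic forms at $\exp(\xi)w$ is $(1+\xi)H^{1,0}(A)$. In particular, a holomorphic class killed by a subspace $T\subset\pp$ remains holomorphic along $\exp(T)w\cap D$.

We will use Satake's classification \cite{Sat}\cite[Section 1.3]{Del}, in the following form. Let $N$ be an irreducible constituent of $H^1(A,\C)$. Then at most one $\mathfrak g_i$ acts non-trivially on $N$, and if one does, then $N=N_1\otimes N_c$, where $\mathfrak g_i$ acts only on $N_1$. We have $N^{1,0}=N_1^+\otimes N_c$, and the possibilities for $N_1^+$ and for the action of $\pp_i=T_wD_i$ are listed in Table \ref{satake}.

\begin{table}[h]
\begin{tabular}{|c|c|c|c|}
\hline
$D_i$ & $\pp_i$ & $N_1^+$ & Action\\
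\hline
Ball $\mathbb B^n$, $n\geq1$ & $U^*$ & $\bigwedge^jU$, $1\leq j\leq n$ & contraction\\
$\mathrm I_{p,q}$, $p,q\geq2$ & $(\C^p\otimes\C^q)^*$ & $\C^p$ or $\C^q$ & contraction\\
$\mathrm{II}_n$, $n\geq5$ & $\bigwedge^2U^*$ & $U$ & contraction\\
$\mathrm{III}_n$, $n\geq2$ & $\Sym^2U^*$ & $U$ & contraction\\
$\mathrm{IV}_n$, $n\geq5$ & $U$ & (half-)spinors of $U$ & Clifford\\
\hline
\end{tabular}
\caption{Satake's list. Here $U=\C^n$, with a non-degenerate quadratic form in the last row.}
\label{satake}
\end{table}

The complex conjugate $\overline N$ is dual to $N$ as a $\mathfrak g_i$-module. Passing from $N$ to $\overline N$ exchanges $j$ with $n+1-j$ in the first row, and $\C^p$ with $\C^q$ in the second.

\subsection{The Ax-Schanuel theorem}

Let $\pi\colon\mathfrak A\to\mathbb A$ be the universal abelian variety of relative dimension $\gamma$, with fixed polarization type and level at least $3$. Let $u\colon\C^\gamma\times\mathfrak H_\gamma\to\mathfrak A$ be its uniformization. An irreducible subvariety of $\mathfrak A$ is \emph{bi-algebraic} if the components of its preimage under $u$ are algebraic.

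\begin{theorem}[Gao]\label{AS}
Let $\Lambda\subset\C^\gamma\times\mathfrak H_\gamma$ be an irreducible analytic germ, and let $F$ be the smallest bi-algebraic subvariety containing $u(\Lambda)$.
\begin{enumerate}
\item We have $\dim\Lambda^{\mathrm{Zar}}+\dim u(\Lambda)^{\mathrm{Zar}}\geq\dim\Lambda+\dim F$.
\item After a finite base change of $\pi(F)$, the variety $F$ is the image of a translate of an abelian subscheme by a torsion section and a constant section of the fixed part.
\end{enumerate}
\end{theorem}

Part (1) follows from \cite[Theorem 1.1]{Gao1}, applied to a component of $\Lambda^{\mathrm{Zar}}\cap u^{-1}(u(\Lambda)^{\mathrm{Zar}})$ containing $\Lambda$. For part (2), see \cite[Proposition 5.3]{Gao2}.

\subsection{Ages}

\begin{definition}
If $h$ is an automorphism of finite order of a vector space $W$, with eigenvalues $e^{2\pi i\theta_j}$ for $0\leq\theta_j<1$, its \emph{age} is $\age(h|W)=\sum_j\theta_j$.
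\end{definition}

Let $V$ be a faithful irreducible representation of a finite group $H$, and let $\Sigma$ be the set of isomorphism classes of its Galois conjugates. Either every member of $\Sigma$ is self-dual or none is. For $h\neq1$ and $V'\in\Sigma$ we have
\begin{equation}\label{dualage}
\age(h|V')+\age(h|V'^*)=\operatorname{rank}(h-1|V')\geq1.
\end{equation}
The next lemma replaces \eqref{dualage} when only one member of each dual pair is available.

\begin{lemma}\label{average}
Suppose that $V$ is not self-dual, and let $\Phi\subset\Sigma$ contain exactly one member of each dual pair. Then, for every $h\neq1$,
\[\frac1{|\Phi|}\sum_{V'\in\Phi}\age(h|V')\geq\frac16.\]
\end{lemma}

\begin{proof}
Choose an eigenvalue $e^{2\pi ia/\ell}$ of $h$ on $V$, with $\ell\geq2$ and $\gcd(a,\ell)=1$. Let $\|\cdot\|$ denote the distance to the nearest integer. For $\sigma\in(\mathbb Z/|H|)^\times$ we have $\age(h|V^\sigma)\geq\|\sigma a/\ell\|$. Exactly one of $\pm\sigma$ carries $V$ into $\Phi$, and the right hand side is the same for both. It therefore suffices to prove that
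\[S(\ell):=\sum_{b\in(\mathbb Z/\ell)^\times}\|b/\ell\|\geq\frac{\varphi(\ell)}6.\]

The sum of $\|b/k\|$ over all $b$ modulo $k$ is $k/4$ for even $k$, and $k/4-1/(4k)$ for odd $k$. By M\"obius inversion,
\[S(\ell)=\frac{\varphi(\ell)}4-\frac14\sum_{k\mid\ell,\ k\text{ odd}}\frac{\mu(\ell/k)}k.\]
The last sum vanishes if $4\mid\ell$. Otherwise, let $\ell'$ be the odd part of $\ell$. The sum then has absolute value $\prod_{p\mid\ell'}(p-1)/\ell'\leq\varphi(\ell)/\ell'$, which proves the claim for $\ell'\geq3$. The remaining case is $S(2)=1/2$.
\end{proof}

\section{Families of Galois covers}\label{covers}

From now on we assume the hypotheses of Theorem \ref{repthm}. Replacing $C$ by its quotient by the kernel of $V$, we may also assume that $V$ is faithful.

\subsection{Spreading out}\label{spread}

Galois covers of $\Proj^1$, equipped with a homomorphism from the Jacobian to a fibre of $\calA$, are parametrized by countably many irreducible varieties. A very general point of $Z$ lies in the image of only those that dominate $Z$. After cutting down and shrinking one of these, we obtain an irreducible variety $B$ with an \'etale map to $Z$, a smooth family $\calC\to B$ of $H$-covers of the line, and a homomorphism $\phi\colon\calJ\to\calA_B$ from its Jacobian that is nonzero on $J_V$. Composing with a multiple of a central idempotent of $\Q[H]$, we may assume that $\phi$ kills the other isotypic components.

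Let $\calP$ be the image of
\[\psi\colon\calJ\longrightarrow\calA_B^{|H|},\qquad y\longmapsto(\phi(h^{-1}y))_{h\in H}.\]
This is a polarized abelian scheme with an action of $H$, and there is an equivariant morphism
\[x\colon\calC\longrightarrow\calP,\qquad c\longmapsto\psi\Big(|H|c-\sum_{h\in H}hc\Big).\]
After a further \'etale base change, we may assume that $\calP$ has a level structure.

Fix a point of $B$ lying over the image of a Hodge generic point $w\in D$, and use the \'etale map to identify a neighbourhood of it with a neighbourhood of $w$. Write $C$, $A$ and $P$ for the fibres at this point. The divisors $\sum_hhc$ are all linearly equivalent, so $x^*$ embeds $H^1(P,\Q)$ in $H^1(C,\Q)$. As a $G$-module, $H^1(P,\Q)$ is a nonzero sum of copies of $H^1(A,\Q)$, and this module structure describes the variation of $\calP$ over $D$. In particular, the moduli map of $\calP$ is quasi-finite on $B$.

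The actions of $G$ and $H$ commute, so
\begin{equation}\label{decomp}
H^1(P,\C)=\bigoplus_{V'\in\Sigma}V'\otimes M_{V'}
\end{equation}
for certain $G_\C$-modules $M_{V'}$. Every $M_{V'}$ is nonzero, because the action of $H$ is defined over $\Q$. Complex conjugation exchanges $M_{V'}^{0,1}$ and $M_{V'^*}^{1,0}$.

\subsection{A nonzero holomorphic form}

Let $W\subset H^{1,0}(P)$ be an $H$-stable subspace of dimension $K\geq1$, and let $T\subset\pp$ be a subspace of dimension $K-1$ that kills $W$. Let $S$ be a small polydisc around $w$ in $\exp(T)w$. The restriction $\calC_S$ is a connected complex manifold of dimension $K$.

Each $\alpha\in W$ stays holomorphic along $S$, so it defines a fibrewise linear function on $\mathrm{Lie}(\calP_S/S)$. This function is constant on each section of the period lattice, so its differential descends to $\calP_S$. Pulling back by $x$, we obtain a closed holomorphic $1$-form $\tilde\alpha$ on $\calC_S$. The map $\alpha\mapsto\tilde\alpha$ is $H$-equivariant. For a basis $\alpha_1,\ldots,\alpha_K$ of $W$, set
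\[\Omega=\tilde\alpha_1\wedge\cdots\wedge\tilde\alpha_K.\]

\begin{proposition}\label{nonzero}
The form $\Omega$ is not identically zero.
\end{proposition}

\begin{proof}
The curve $x(C)$ lies in no translate of a proper abelian subvariety of $P$. There are only countably many torsion translates of such subvarieties, so we may choose $c\in C$ such that $x(c)$ lies in none of them.

Suppose that $\Omega=0$, and let $f_1,\ldots,f_K$ be primitives of the $\tilde\alpha_j$ near $c$. The map $(f_1,\ldots,f_K)$ has identically zero Jacobian, so $c$ is not isolated in its fibre. Hence there is an irreducible germ of a curve $L\subset\calC_S$ through $c$ on which every $f_j$ is constant. As $\tilde\alpha_1$ is nonzero on $C$, the projection $L\to S$ is non-constant.

Put $\gamma=\dim P$ and map $\calP$ to the universal abelian variety $\mathfrak A$. Let $\Lambda\subset\C^\gamma\times\mathfrak H_\gamma$ be a lift of the image of $x(L)$, and let $F$ be as in Theorem \ref{AS}. We estimate the terms in that theorem.

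First, the fixed part of $\mathfrak A$ over any finite cover of $\pi(F)$ is zero. Otherwise, some nonzero rational sub-Hodge structure of $H^1(P,\Q)$ would be constant along the projection of $L$. But such a substructure is a sum of copies of the $G$-module $H^1(A,\Q)$, whose Hodge filtration determines the point of $D$. By Theorem \ref{AS}(2), $F$ is therefore a torsion translate of an abelian subscheme. It contains the image of $x(c)$, so by the choice of $c$ this subscheme has full relative dimension. Thus
\[\dim F=\dim\pi(F)+\gamma.\]

Next, $L$ lies in the restriction of $\calC$ to the preimage of $\pi(F)$ in $B$. As the moduli map is quasi-finite,
\[\dim u(\Lambda)^{\mathrm{Zar}}\leq\dim\pi(F)+1.\]

Finally, the projection of $\Lambda$ to $\mathfrak H_\gamma$ lies in the image of $\exp(T)w$, which is algebraic of dimension $K-1$. In the coordinates on $\C^\gamma$, the function defined by $\alpha_j$ is a linear form with constant coefficients, because it takes constant values on the $\gamma$ constant generators of the period lattice. These $K$ linear forms are independent, and they are constant on $\Lambda$. Hence
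\[\dim\Lambda^{\mathrm{Zar}}\leq(K-1)+(\gamma-K)=\gamma-1.\]
Theorem \ref{AS}(1) now gives $\dim\Lambda\leq0$. This is a contradiction, as $\Lambda$ is a curve.
\end{proof}

\subsection{The basic inequality}

For each branch point $b$ of $C\to\Proj^1$, choose a point above it and let $e_b$ be the ramification index. Let $h_b\neq1$ be the generator of its stabilizer that acts on the cotangent line by $e^{2\pi i/e_b}$. For a set $X$ of holomorphic classes, write $\Ann(X)\subset\pp$ for the subspace that kills $X$.

\begin{proposition}\label{inequality}
Let $W\subset H^{1,0}(P)$ be a nonzero $H$-stable subspace such that $\dim\Ann(W)\geq\dim W-1$. Then
\[\sum_b\big(1-\age(h_b|W)\big)\geq2.\]
\end{proposition}

\begin{proof}
Choose $T\subset\Ann(W)$ of dimension $K-1$, where $K=\dim W$, and form $\Omega$ as above. In coordinates $v=(v_1,\ldots,v_{K-1})$ on $S$, write $\Omega=\beta\wedge dv_1\wedge\cdots\wedge dv_{K-1}$, where $\beta$ is a relative holomorphic $1$-form. By Proposition \ref{nonzero}, $\beta$ is nonzero on a general fibre.

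Near the chosen point above $b$, take coordinates $(s,v)$ in which $h_b$ multiplies $s$ by $\zeta=e^{2\pi i/e_b}$. Choose the basis of $W$ so that $h_b\alpha_j=\zeta^{a_j}\alpha_j$, with $0\leq a_j<e_b$. Then $\tilde\alpha_j$ has a local primitive that is an eigenfunction with the same eigenvalue, so is divisible by $s^{a_j}$. Consequently, $\tilde\alpha_j$ is $s^{a_j}$ times a holomorphic combination of $ds/s$ and the $dv_i$. It follows that $\beta$ vanishes along $s=0$ to order at least
\[\sum_ja_j-1=e_b\age(h_b|W)-1.\]

The same holds at each of the $|H|/e_b$ points above $b$. Comparing the number of zeros of $\beta$ on a general fibre with Hurwitz's formula, we obtain
\[|H|\sum_b\Big(\age(h_b|W)-\frac1{e_b}\Big)\leq2g(C)-2=|H|\Big(-2+\sum_b\Big(1-\frac1{e_b}\Big)\Big),\]
which is the required inequality.
\end{proof}

\begin{corollary}\label{pair}
Let $m\in M_{V_1}^{1,0}$ and $m'\in M_{V_2}^{1,0}$ be linearly independent elements of $\bigoplus_{V'\in\Sigma}M_{V'}$. Suppose that $V_2\cong V_1^*$, or that $V$ is self-dual. Then
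\[\dim\Ann(m,m')\leq2\rho-2.\]
\end{corollary}

\begin{proof}
The subspace $W=(V_1\otimes m)\oplus(V_2\otimes m')$ has dimension $2\rho$ and annihilator $\Ann(m,m')$. In both cases, \eqref{dualage} shows that every $h\neq1$ has age at least $1$ on $W$. The conclusion of Proposition \ref{inequality} therefore fails, so its hypothesis must fail too.
\end{proof}

\section{Bounding the dimension}\label{bounds}

It remains to find vectors in \eqref{decomp} with large annihilators. Note that every $\mathfrak g_i$ acts non-trivially on some irreducible $G_\C$-submodule $N\subset M_{V'}$, and that $\overline N$ is then a submodule of $M_{V'^*}$.

\subsection{Domains other than balls}

Define an integer $\delta(D)$ by Table \ref{delta}, in which $D_1$ denotes a factor of smallest dimension.

\begin{table}[h]
\begin{tabular}{|c|c|c|}
\hline
$D$ & $\dim D$ & $\delta(D)$\\
\hline
$(\mathbb B^1)^r$, $r\geq2$ & $r$ & $r-2$\\
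Other reducible domains & $\dim D$ & $\dim D-\dim D_1$\\
$\mathrm I_{p,q}$, $p,q\geq2$ & $pq$ & $(p-1)(q-1)$\\
$\mathrm{II}_n$, $n\geq5$ & $n(n-1)/2$ & $(n-2)(n-3)/2$\\
$\mathrm{III}_n$, $n\geq2$ & $n(n+1)/2$ & $(n-1)(n-2)/2$\\
$\mathrm{IV}_n$, $n\geq5$ & $n$ & $\lceil n/2\rceil-2$\\
\hline
\end{tabular}
\caption{The invariant $\delta(D)$.}
\label{delta}
\end{table}

\begin{proposition}\label{higherrank}
If $D$ is not a ball, then $\delta(D)\leq2\rho-2$ and $\dim D\leq4\rho$.
\end{proposition}

\begin{proof}
For the first inequality, we find a pair as in Corollary \ref{pair} whose annihilator has dimension at least $\delta(D)$.

Suppose first that $D$ is reducible, and choose $N$ on which $\mathfrak g_1$ acts non-trivially. All of $\pp_2,\ldots,\pp_r$ kill both $N$ and $\overline N$. So we are done if there are independent vectors $m\in N^{1,0}$ and $m'\in\overline N{}^{1,0}$. If there are none, then $V$ is self-dual and $\dim N=2$. In this case all constituents have dimension $2$, so $D$ is a polydisc. Take nonzero vectors $m\in N^{1,0}$ and $m'\in(N')^{1,0}$, where $\mathfrak g_2$ acts non-trivially on $N'$. Both are killed by $\pp_3,\ldots,\pp_r$.

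Now suppose that $D$ is irreducible, and choose $N$ on which $\pp$ acts non-trivially. We take $m\in N^{1,0}$ and $m'\in\overline N{}^{1,0}$ to be pure tensors, with first factors chosen as follows.
\begin{itemize}
\item For $\mathrm I_{p,q}$, take nonzero vectors in $\C^p$ and $\C^q$. Their annihilator is the space of bilinear forms on $\C^{p-1}\times\C^{q-1}$.
\item For $\mathrm{II}_n$ (resp. $\mathrm{III}_n$), take two independent vectors in $U$. Their annihilator is the space of alternating (resp. symmetric) forms on a quotient of dimension $n-2$.
\item For $\mathrm{IV}_n$, take pure spinors, each of which is killed by a maximal isotropic subspace of $U$. For odd $n$, choose the two subspaces to meet in codimension one in each. For even $n$, choose them to meet in codimension one or two, according to whether the chiralities are opposite or equal. The intersection has dimension at least $\lceil n/2\rceil-2$.
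\end{itemize}
In each case $\Ann(m)\neq\Ann(m')$, so $m$ and $m'$ are independent and Corollary \ref{pair} applies.

For the second inequality, it is enough to check that $\dim D\leq2\delta(D)+4$ in each row of Table \ref{delta}. This is clear for reducible domains and for $\mathrm{IV}_n$. For $\mathrm I_{p,q}$, $\mathrm{II}_n$ and $\mathrm{III}_n$ it follows from $(p-2)(q-2)\geq0$, $(n-4)(n-5)\geq0$ and $(n-3)(n-4)\geq0$ respectively.
\end{proof}

\subsection{Balls}

Let $D=\mathbb B^n$, so that $\pp=U^*$. For a subspace $U_0\subset U$, the space $\bigwedge^jU_0$ is killed by $U_0^\perp$, which has dimension $n-\dim U_0$.

\begin{proposition}\label{ball}
If $V$ is self-dual, then $n\leq4\rho-1$. Otherwise, $n\leq\max(6\rho+4,8\rho-2)$.
\end{proposition}

\begin{proof}
We may assume that $n\geq3$. Consider any $N$ on which $\pp$ acts non-trivially. After exchanging $N$ and $\overline N$ if necessary, we have $N_1^+=\bigwedge^jU$ with $1\leq j\leq(n+1)/2$.

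Suppose that $V$ is self-dual. Taking $\dim U_0=j+1$, we find two independent vectors in $N^{1,0}$ that are killed by $U_0^\perp$. Corollary \ref{pair} gives $(n-3)/2\leq n-j-1\leq2\rho-2$, so $n\leq4\rho-1$.

Now suppose that $V$ is not self-dual. For a basis $\epsilon_1,\ldots,\epsilon_n$ of $U$, the vectors $\epsilon_1\wedge\cdots\wedge\epsilon_j$ and $\epsilon_1\wedge\cdots\wedge\epsilon_{n+1-j}$ give elements of $N^{1,0}$ and $\overline N{}^{1,0}$ whose common annihilator has dimension $j-1$. By Corollary \ref{pair},
\begin{equation}\label{jbound}
j\leq2\rho-1.
\end{equation}

Assume, for a contradiction, that $n\geq6\rho+5$ and $n\geq8\rho-1$. Fix a subspace $U_0\subset U$ of dimension $n_0=n-6\rho+1$, and set $T=U_0^\perp$. Then $\dim T=6\rho-1$, $n_0\geq6$ and $n_0\geq2\rho$.

We claim that each dual pair in $\Sigma$ has a member $V'$ such that $T$ kills a six-dimensional subspace of $M_{V'}^{1,0}$. To see this, choose an irreducible submodule $N$ in the multiplicity space of one member of the pair. If $\pp$ acts non-trivially on $N$, arrange that $j\leq(n+1)/2$ as above. By \eqref{jbound} we have $1\leq j<n_0$, so $\bigwedge^jU_0$ has dimension at least $n_0\geq6$, as required. If $\pp$ acts trivially, then $T$ kills all of $N^{1,0}$ and $\overline N{}^{1,0}$. Their dimensions add up to $\dim N$, which is at least $n+1\geq12$ because all constituents have the same dimension. This proves the claim.

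Let $\Phi$ consist of one such member of each pair. For each $V'\in\Phi$, we obtain a subspace $W\cong(V')^{\oplus6}$ of $H^{1,0}(P)$ that is killed by $T$. As $\dim T=\dim W-1$, Proposition \ref{inequality} gives
\[\sum_b\big(1-6\age(h_b|V')\big)\geq2.\]
But, by Lemma \ref{average}, the average of the left hand side over $V'\in\Phi$ is at most zero.
\end{proof}

Propositions \ref{higherrank} and \ref{ball} together prove Theorem \ref{repthm}.

\subsection{Gonality}

\begin{proof}[Proof of Theorem \ref{gonthm}]
Let $C_0$ be a curve with a non-constant map to $A$ and a map of degree $d$ to $\Proj^1$. Let $C\to\Proj^1$ be the Galois closure, with group $H\subset S_d$. The image of $J(C_0)$ in $J(C)$ lies in the sum of the $J_V$, where $V$ runs over the non-trivial constituents of the permutation representation $\C^d$. So $A$ occurs in $(C,V)$ for one such $V$, whose degree satisfies $\rho\leq d-1$.

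In the first case of Theorem \ref{repthm}, we obtain $\dim Z\leq4d-4$. In the second case, $\C^d$ contains both $V$ and $V^*$, so $2\rho\leq d-1$ and $d\geq3$. Then $\dim Z\leq\max(3d+1,4d-6)\leq4d-2$.
\end{proof}

When $D$ is not a ball, the same argument and Proposition \ref{higherrank} give the sharper estimate
\begin{equation}\label{refined}
d\geq2+\frac{\delta(D)}2.
\end{equation}

\begin{remark}
If $G^{\mathrm{ad}}$ is $\Q$-simple, then Theorem \ref{gonthm} holds without assuming that $A$ is simple, for curves that generate $A$. Indeed, any non-isotrivial simple isogeny factor of $\calA$ is a simple Shimura family with the same domain.
\end{remark}

We also obtain a statement of Coleman type for isogeny factors, which is uniform in the genus.

\begin{corollary}
Let $\calC\to B$ be a family of smooth curves of gonality at most $d$ over an irreducible variety. Let $\calA\to B$ be a polarized quotient of its Jacobian, with simple very general fibre. If the image of $B$ in the moduli space of polarized abelian varieties has dimension greater than $4d-2$, then the points where $\calA$ has complex multiplication are not Zariski dense in $B$.
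\end{corollary}

\begin{proof}
After an \'etale base change and an isogeny, we may assume that the polarization is principal. If the CM points were dense, then the closure of the image of $B$ would be a special subvariety, by the Andr\'e-Oort conjecture for the Siegel moduli space, proved by Tsimerman \cite{Tsi}. This contradicts Theorem \ref{gonthm}.
\end{proof}

\subsection{Examples}

\begin{example}
Let $A$ be a very general abelian $g$-fold with multiplication by a totally real field of degree $g\geq2$. Here $D=(\mathbb B^1)^g$, so \eqref{refined} shows that every curve in $A$ has gonality at least $g/2+1$. In particular, $A$ contains no hyperelliptic curve when $g\geq3$.

Simplicity matters here, as a classical construction shows. For distinct $\lambda_1,\lambda_2,\lambda_3\notin\{0,1\}$, consider the normalized fibre product over the $t$-line of the elliptic curves $y_i^2=t(t-1)(t-\lambda_i)$. Its quotient by the simultaneous sign change is a biquadratic cover of the line branched only at the three points $\lambda_i$, so is rational. A general product of three elliptic curves is therefore generated by a hyperelliptic curve.
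\end{example}

\begin{example}
A very general abelian variety of Weil type of dimension $2n\geq4$ is simple, with $D=\mathrm I_{n,n}$. So each of its curves has gonality at least $2+(n-1)^2/2$. Likewise, the simple factors of the Kuga-Satake variety of a very general polarized K3 surface have $D=\mathrm{IV}_{19}$, so this variety contains no curve of gonality less than $6$.
\end{example}

\begin{example}
The inequality $\delta(D)\leq2\rho-2$ can be an equality. This happens for Jacobians of curves of genus two, where $D=\mathrm{III}_2$ and $\rho=1$. It also happens for $D=\mathrm{III}_6$ and $\rho=6$. Indeed, Alexeev, Donagi, Farkas, Izadi and Ortega \cite{ADFIO} showed that a general principally polarized abelian sixfold is a Prym-Tyurin variety of a cover of the line with monodromy group $W(E_6)$, and it occurs in the reflection representation of that group.
\end{example}

\begin{example}
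Finally, consider the cyclic covers $y^6=\prod_{i=1}^{12}(t-a_i)$. The primitive parts of their Jacobians fill out an open subset of a simple Shimura family over a quotient of $\mathbb B^9$ \cite{DM}\cite{Mos}. Here $\rho=1$, so the exception for balls in Theorem \ref{repthm} is necessary, and the bound $10$ given there cannot be lowered below $9$.
\end{example}

\end{document}
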